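# Capacitated clustering to minimize the sum of squared distances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the task of dividing $n$ points of a metric space among $k$ centers, at most $U$ points to a center, so that the sum of the squared distances to the centers is as small as possible. This is the *uniform capacitated $k$-means* problem.

We give a randomized polynomial-time algorithm whose approximation ratio is constant in every metric space. It exceeds neither $k$ nor $U$, and it extends to every fixed higher integer power of the distances.

## 1 Introduction

Many applications of clustering limit the size of a cluster. Suppose, for instance, that a database must be spread over $k$ identical machines. Similar records should be stored together, but no machine can hold more than $U$ of them. Size constraints have long been added to the $k$-means heuristic [5], without a guarantee on the result.

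Without capacities, $k$-median and $k$-means have constant-factor approximations [18]. With capacities, most work concerns $k$-median and relaxes a constraint. Charikar, Guha, Tardos and Shmoys [9] obtain a constant ratio after tripling the capacities. Li [21] obtains one with $(1+\epsilon)k$ centers, and Byrka, Rybicki and Uniyal [7] and Demirci and Li [14] obtain one with capacities enlarged by a factor $1+\epsilon$. When both constraints are respected, tree embeddings give the ratio $O(\log k)$ [1], which recent papers still report as the best known [10, 24]; see also [13].

Less is known for squared distances, to which the usual tree embedding argument does not apply. Cohen-Addad and Li [12] achieve the ratio $9+\epsilon$ in time exponential in $k$. Cohen-Addad [11] gives a quasi-polynomial approximation scheme in doubling metrics. Cheng, Mo and Ding [10] give a constant ratio in low dimension with $(1+\epsilon)k$ centers. We know of no earlier polynomial-time constant-factor approximation for capacitated $k$-means that respects both constraints, even for uniform capacities.

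The problem studied here is the following. The input consists of $n$ *clients*, a finite set of *sites*, a rational metric $d$ on them, and integers $k,U\le n$. Several clients or sites may share a point. A solution opens at most $k$ sites and assigns each client to an open site, at most $U$ clients to each. Its cost is the sum of the $p$-th powers of the assignment distances. The case $p=2$ is $k$-means.

**Theorem 1.** *Fix an integer $p\ge2$. There is a randomized polynomial-time algorithm that, on every feasible instance, returns with probability at least $2/3$ a feasible solution of cost $O(\mathrm{OPT})$. The constant depends only on $p$.*

Taking $n=kU$ gives a constant ratio for clusters of equal size. The theorem also covers Euclidean $k$-means in any dimension, since placing one site at each client loses only a factor 2. The constant is large and we do not optimize it. We do not treat non-uniform capacities.

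Our decomposition resembles that of Henzinger, Leniowski and Mathieu [17] for dynamic sum-of-radii clustering, and borrows its scales and terminology. They enlarge well-separated balls, at scales that are powers of 5, into a laminar family of *areas*, and then optimize over solutions that respect the areas. Their bounds depend on the doubling dimension. We grow areas only where the number of clients is locally far from a multiple of $U$, and obtain the following in any metric (Theorem 12):

1. Centers can be redistributed inside an area, at a price paid by the cost and the unused capacity of the optimal solution.
2. The passage to areas stretches each distance by a constant factor in expectation.
3. Some near-optimal solution gives each area a known number of centers, plus at most one lightly loaded center.

The algorithm has three phases. Section 2 replaces $p$-th powers by the distances of a new metric. Section 3 builds the areas in that metric. Section 4 solves the restricted problem, which by the third property is close to an uncapacitated one.

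The main contributions are the linearization of Section 2 and the rule for growing areas. Several familiar ideas enter as well. The radii $r(x)$ adapt those of Mettu and Plaxton [22], and choosing the first client in a random order recalls [8]. Passing clients along a tree recalls Khuller and Sussmann [19]. Our areas combine features of moats [15], random decompositions [4] and portals [2]. Lemma 8 was suggested by lifting theorems for functions of small mean oscillation [6]. Section 4 uses the swap analysis of [3, 16], alternating paths as in [20], Lagrangian relaxation [18], and an argument of Li [21].

## 2 Preprocessing phase

Give each client mass $1/U$ and divide all costs by $U$, so that capacities equal 1. Let $P$ be the set of points that hold clients, and let $a(X)$ be the mass in $X$. Balls $B(x,r)$ are closed. For a vector $z$, we write $|z|$ for the sum of its entries.

A *clustering* is a partition of the clients into clusters of mass at most 1, with arbitrary and possibly coinciding centers. We may split clients fractionally, by the integrality of minimum-cost flows. Since $(x_1+\dots+x_t)^p\le t^{p-1}\sum x_i^p$, moving mass in $O(1)$ stages costs $O(1)$ times the sum of the costs of the stages.

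For a flow $f$, let $\operatorname{div}f$ be outflow minus inflow, and let $d(f)=\sum f_{xy}d(x,y)$. In the *linear problem* we choose an integer vector $z$ of facilities and pay
$$T(z)=\min\{d(f): a-\operatorname{div}f\le z\}.$$
Until Section 4.3, the bound $k$ is replaced by a price $\lambda>0$ per center. The following tool is proved in Sections 3 and 4.

**Theorem 2.** *A randomized polynomial-time algorithm for the linear problem returns $z\ge0$ with $\mathbb E[T(z)+\lambda|z|]\le\beta_0T(z^*)+\lambda|z^*|$ for every integer vector $z^*\geq 0$. Here $\beta_0\ge1$ is an absolute constant.*

### 2.1 Linearization of distances

A well-populated ball can forward mass cheaply: it keeps the incoming clients and sends its own onward. We build a metric that reflects this. Let $\alpha\le1/100$ be a positive constant, fixed later.

> - For $x\in P$, let $r(x)$ be the least $r\ge0$ with $a(B(x,r))\ge1/8$ or $a(B(x,r))\,r^p\ge\lambda$.
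> - Let $\tilde d$ be the shortest-path metric on $P$ for the edge lengths $d(x,y)\,(d(x,y)+r(x)+r(y))^{p-1}$.
> - Order the clients uniformly at random. Let $\hat x$ be the position of the first client in $B(x,\alpha r(x))$. Move each client $j$ to $\hat\jmath$.

The edge lengths may be rounded to rationals within a factor 2. The function $r$ is 1-Lipschitz. The clients at distance less than $r(x)$ from $x$ have mass $m<1/8$, and $m\,r(x)^p\le\lambda$.

Let $M=\sum_j d(j,\hat\jmath)^p/U$, and let $\tilde T$ be the linear cost of the moved clients in the metric $\tilde d$. In this section only $O_\alpha(\cdot)$ depends on $\alpha$.

**Lemma 3.** *For every clustering with $k^*$ clusters and cost $K^*$, there are a number $t\ge0$ and a random integer vector $z\ge0$ such that $|z|\le k^*-t$ and $\mathbb E[\tilde T(z)+M]\le O_\alpha(K^*)+O(\alpha\lambda t)$.*

*Proof.* Move each center to the nearest client of its cluster, losing a factor $2^p$. Call a cluster *light* if its mass is at most $1/4$. Any other cluster, with center $o$, costs at least $r(o)^p/8$.

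Scan the light clusters. If the current center is within $5\alpha r(l)$ of the center $l$ of an earlier *leader*, move it to $l$ and call the cluster a *follower*. Otherwise the cluster becomes a leader. Let $t$ be the number of leaders with followers, and merge each of them with one of its followers. For each remaining cluster, with center $o$, put a facility at $\hat o$.

For a client $j$ whose center is now $o$, let $c_j=d(j,o)^p+(d(j,o)+\alpha r(o))\,r(o)^{p-1}$. As $r$ is 1-Lipschitz,
$$d(j,\hat\jmath)^p+\tilde d(\hat\jmath,\hat o)=O(c_j),\qquad \alpha r(j)^p=O(c_j).$$
For a leader at $l$, let $G_l$ consist of the clients of that leader and its followers that lie at distance less than $\alpha r(l)/4$ from $l$.

We first bound $\sum c_j/U$ over the clients in no $G_l$. Clusters that were not light contribute $O(K^*)$. Let $j$ belong to a light cluster whose center went from $o$ to $l$. If $d(j,o)\ge\alpha r(l)/4$, then $c_j=O_\alpha(d(j,o)^p)$. Otherwise the cluster is a follower, $d(j,l)<6\alpha r(l)$ and $c_j=O(\alpha r(l)^p)$. Such clients contribute $O(\alpha\lambda)$ for each of the $t$ leaders.

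Now let $G=G_l$ be nonempty and $r=r(l)$. Let $Q$ be the set of all clients in $B(l,2\alpha r)$. By the choice of leaders, these sets $Q$ are disjoint. For $x\in G\cup\{l\}$, the clients of $B(x,\alpha r(x))$ include $G$ and lie in $Q$.

Suppose that the first client of $Q$ is in $G$. Then all these points $\hat x$ equal one uniformly random member of $G$. The clients of $G$ pay nothing in $\tilde d$, and their expected moving cost is $O(\sum_{j\in G}d(j,l)^p/U)$. This is $O(\alpha\lambda)$, and it is also $O(1)$ times the cost of the leader if there is no follower.

The other case has probability $|Q\setminus G|/|Q|$ and costs $O(|G|\alpha r^p/U)$. Its expected contribution is thus $O(\sum_{j\in Q\setminus G}c_j/U)$, and these terms were bounded above. ∎

### 2.2 Turning flows into clusters

**Lemma 4.** *Consider nodes placed in the metric space, with masses $a$, an integer vector $z$, and a flow $f$ such that $0\le a-\operatorname{div}f\le z$. Call a node* thin *if its mass is below $1/8$, and suppose that no thin node has both inflow and outflow. Then one can compute a clustering with at most $|z|$ clusters and cost $O(K)$, where $K=\sum f_{xy}d(x,y)^p$.*

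*Proof.* Move the outflow of the thin nodes along its arcs. Replace $f$ by a basic optimal solution of $a-\operatorname{div}f\le z$, with costs $d^p$, over the arcs that leave nodes which are now not thin. Its support is a forest, and each tree has at most one node with slack. Let $\gamma=1/80$.

*Thin nodes.* Let $s$ be thin with inflow $I>0$, and let $v$ be its nearest in-neighbor. Redirect the other arcs entering $s$ to $v$, and send $I$ from $v$ to $s$. Each arc is redirected at most once, so the cost stays $O(K)$.

If $I\ge\gamma$, move the mass and facilities of $s$ to $v$; the arc $vs$ pays for this. Otherwise move mass $I$ from $v$ to $s$ and serve $s$ by itself. In the latter case the load of $s$ lies strictly between 0 and 1, so this happens at most once per tree. Thin nodes without inflow also serve themselves.

*High degrees.* Root the remaining trees, and mark the edges with flow at least $\gamma$. At each node $v$, sort the unmarked edges to its children by decreasing length. Cut them into consecutive groups of total flow in $[\gamma,2\gamma)$; the last group may carry less. In each group but the first, choose a child $w$, reattach the other edges of the group from $v$ to $w$, and mark $vw$, adjusting its flow.

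If $L$ is the greatest length in such a group, the preceding group costs at least $\gamma L^p$. Hence the unmarked edges still cost $O(K)$, and the $p$-th powers of the marked lengths sum to $O(K)$. Each node now meets at most $4\gamma$ units of unmarked flow. Move mass along the unmarked edges. Every node keeps at least $1/8-5\gamma=1/16$.

*Cutting.* The mass of each component of marked edges is at most its number of facilities. Run a depth-first search in the component, listing nodes of even depth on entry and nodes of odd depth on exit (compare [23]). Consecutive nodes are joined by walks of at most three edges, and these walks use each edge at most twice.

Cut the mass, in this order, into clusters of mass 1 and a remainder. A cluster meets at most 18 consecutive nodes, and each gap is spanned by at most one cluster. So the total cost is $O(K)$. ∎

### 2.3 Maximal sets of distant relays

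**Lemma 5.** *Given an integer vector $z\ge0$, one can compute a clustering with at most $|z|+O(\tilde T(z)/\lambda)$ clusters and cost $O(\tilde T(z)+M)$.*

*Proof.* Scan $P$ by increasing $r$, and make $x$ a *relay* if no earlier relay is within $20r(x)$. Distinct relays satisfy $d(u,v)>20\max(r(u),r(v))$.

The relay $u$ nearest to a point $x$ satisfies $d(x,u)\le20r(x)$ and $r(u)\le2r(x)$. Indeed, some relay $v$ with $r(v)\le r(x)$ is within $20r(x)$ of $x$, and either $v=u$ or $20r(u)<d(u,v)\le40r(x)$.

Form a graph $H$ with one node per relay, joined pairwise by edges of length $d(u,v)^p$. Attach each $x\in P$ as a leaf to its nearest relay by an edge of length $r(x)^p$. If $r(x)=0$, identify the leaf with that relay, which is $x$ itself. All edges at $u$ have length at least $(r(u)/2)^p$.

Take an optimal assignment for $\tilde T(z)$ and a shortest path for each client. Cut the path at points $x_0,x_1,\dots$, where $x_{i+1}$ is the first later vertex farther than $r(x_i)/2$ from $x_i$, or the end of the path.

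Each piece has length $\Omega(d(x_i,x_{i+1})^p)$. If $d(x_i,x_{i+1})\le r(x_i)$, this holds because each of its edges has an end with $r\ge r(x_i)/2$. Otherwise its last edge covers at least half of that distance.

If the whole path stays within $r(x_0)/2$ of $x_0$, move the client to its facility. Otherwise every piece but the last, and in any case the first, has $d(x_i,x_{i+1})>r(x_i)/2$. Then $\sum_i r(x_i)^p$ is also $O(1)$ times the length of the path, and so is the $H$-distance between its ends.

Each client $j$ is now within $r(j)$ of its original position. An optimal assignment in $H$ costs $O(\tilde T(z))$; route it along shortest paths.

The *stock* of a relay $u$ is the set of clients originally in $B(u,r(u))$. They now lie within $3r(u)$ of $u$, on *stock leaves* of $u$ whose edges have length at most $(4r(u))^p$. Treat $u$ by the first case that applies.

1. *Some stock leaf has mass at least $1/8$.* Merge $u$ into that leaf. This includes the case $r(u)=0$.
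2. *Some stock leaf has unused capacity.* By optimality, no path continues from $u$ to another relay. Shortcut $u$ on every path. A path is shortcut at most once.

In the remaining cases each stock leaf has no facility or is full, so its edge carries at least its mass.

3. *The stock has mass at least $1/8$.* Move the mass of the stock leaves to $u$, add the reverse flow, and cancel opposite flows. The edges of these leaves pay for this.
4. *Otherwise*, these edges cost $\Omega(\lambda)$, and $r(u)^p\ge8\lambda$. Stop every path at the first such relay it visits, and add there as many facilities as are needed. Each stopped path has length $\Omega(\lambda)$, so $O(\tilde T(z)/\lambda)$ facilities are added in all.

The resulting flow has $\sum f_{xy}d(x,y)^p=O(\tilde T(z))$. Only nodes from cases 1 and 3 have both inflow and outflow, and they are not thin. Apply Lemma 4. ∎

**Corollary 6.** *For a constant $\beta\geq 1$, one can compute a random clustering with $k'$ clusters and cost $K$ such that $\mathbb E[K+\lambda k']\le\beta\,\mathrm{OPT}+\lambda k$.*

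*Proof.* Lemma 5 gives $K+\lambda k'\le c\,(\tilde T(z)+M)+\lambda|z|$, with $c$ independent of $\alpha$. Choose $z$ by Theorem 2 in the metric $c\,\tilde d$. By Lemma 3, the expectation is at most $O_\alpha(\mathrm{OPT})+O(\alpha\lambda t)+\lambda(k-t)$. Choose $\alpha$ so that the middle term is at most $\lambda t$. ∎

## 3 Decomposition phase

Until Section 4.3 we consider the linear problem in an arbitrary finite metric $(P,d)$, scaled to have integer distances. Put $\varepsilon=10^{-5}$ and $\eta=20\varepsilon$.

### 3.1 Quiet vectors

A *bump* at $(u,r)$ is a 1-Lipschitz function with values in $[0,r]$ that vanishes outside $B(u,r)$. Given a function $\kappa$, a vector $q$ is *quiet* for $\kappa$ if $|\langle\psi,q\rangle|\le\eta r$ for every bump $\psi$ at $(u,r)$ with $r\le\kappa(u)/30$.

**Lemma 7** (Peeling). *Let $q$ be quiet for $\kappa$. Let $\psi\ge0$ be 1-Lipschitz, with $\psi\le\kappa$ on a set $S$, and put $\psi'=\min(\psi,31\,d(\cdot,S))$. Then $\psi-\psi'$ vanishes outside $\bigcup_{s\in S}B(s,\kappa(s)/30)$, and $\langle\psi-\psi',q\rangle\le3\eta\sum_{s\in S}\psi(s)$.*

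*Proof.* Take the minimum with $31\,d(\cdot,s)$ for one $s$ at a time. The decrease $h_s$ is 62-Lipschitz, and $0\le h_s\le(\psi(s)-30\,d(\cdot,s))^+$. Hence $h_s/62$ is a bump at $(s,\psi(s)/30)$. ∎

Now consider a metric on $W\cup\{\infty\}$, and put $\kappa=d(\cdot,\infty)$. For $v\in\mathbb R^W$, let $\|v\|$ be the least cost of a flow with divergence $v$ on $W$. By duality, this is the maximum of $\langle\varphi,v\rangle$ over 1-Lipschitz $\varphi$ with $\varphi(\infty)=0$. We view an integer vector as a collection of positive and negative units.

**Lemma 8** (Cancellation). *Let $q$ be quiet for $\kappa$, let $m\in\mathbb Z^W$ and $w\ge0$, and put $E=\|q-m+w\|$.*

*(a) At total distance $O(E)$, each negative unit of $m$ can be assigned either to $\infty$ or to a positive unit of its own.*

*(b) There is $\sigma$ with $-w\le\sigma\le w$ and $\|q-\sigma\|=O(E)$.*

*Proof.* (a) Let $J$ be an optimal assignment, of cost $c$. Let $\mu(x,r)$ be the cost in $J$ of the negative units in $B(x,r)$. For a negative unit $x$, let $r_x$ be the largest $r\le\kappa(x)/90$ with $\mu(x,r)\ge r/2$.

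Consider the variant in which $x$ is either matched to a positive unit or dropped at penalty $r_x$. Let $J'$ be optimal for it, of cost $c'$. We claim that $c\le181c'$.

From each dropped $x$, follow the path that alternates between $J$ and $J'$. It ends at $\infty$ or at a positive unit unused by $J'$, and these paths share no unit. Let $s$ and $s'$ be the lengths of its $J$-edges and its $J'$-edges, and put $r=2(s'+r_x)$.

- If $r>\kappa(x)/90$, assign $x$ to $\infty$, at cost at most $180(s'+r_x)$.
- Otherwise $\mu(x,r)<r/2$. By induction along the path, all its negative units lie in $B(x,r)$. Hence $s<r/2=s'+r_x$, and we switch the path to $J$.

This turns $J'$ into an assignment and proves the claim.

By linear programming duality, there are numbers $y_x\le r_x$ for the negative units and $y'_v\ge0$ for the positive units, with $y_x-y'_v\le d(x,v)$ and $c'=\sum y_x-\sum y'_v$. The function $\varphi=\max_x(y_x-d(x,\cdot))^+$ is 1-Lipschitz and vanishes at $\infty$, so
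$$c'\le-\langle\varphi,m\rangle\le E-\langle\varphi,q\rangle.$$

Greedily, by decreasing radius, choose disjoint balls $B(x_i,r_{x_i})$. Attach each $x$ to a chosen ball that meets $B(x,r_x)$ and has radius at least $r_x$. Disjointness gives $\sum_i r_{x_i}\le2c$. Build the maximum $\varphi$ one group at a time. Half of the $i$-th increment is a bump at $(x_i,3r_{x_i})$, so $|\langle\varphi,q\rangle|\le12\eta c$. Since $181\cdot12\eta<1/2$, we obtain $c\le362E$.

(b) Let $m'\ge0$ consist of the unmatched positive units. Then $\|q-m'+w\|\le E'=363E$. For every 1-Lipschitz $\psi\ge0$ that vanishes at $\infty$,
$$0\le\langle\psi,m'\rangle\le\langle\psi,q\rangle+\langle\psi,w\rangle+E'.$$
Apply Lemma 7 to the support of $m'$. Since $\psi'$ vanishes there,
$$\langle\psi,q\rangle\le\langle\psi',q-m'+w\rangle+3\eta\langle\psi,m'\rangle\le31E'+\tfrac12\langle\psi,m'\rangle.$$
Together these give $|\langle\psi,q\rangle|\le\langle\psi,w\rangle+63E'$. By the minimax theorem,
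$$\min_\sigma\|q-\sigma\|=\max_\varphi\big(\langle\varphi,q\rangle-\langle\varphi^++\varphi^-,w\rangle\big)\le126E'.\qquad∎$$

### 3.2 Hierarchical decomposition into areas

Fix a scale $\Lambda>0$. The constants of this section do not depend on it.

We maintain a partition $V$ of $P$ into *areas*, each with a *toll* $\tau_A$. Initially the areas are singletons of toll 0. Let $\ell(A,B)$ be the least distance between a point of $A$ and a point of $B$. Let $D$ be the shortest-path metric on $V$ for the edge lengths $\max(\ell(A,B),\tau_A,\tau_B)$.

The *base* of $A$ is $b_A=\lceil a(A)-\varepsilon\rceil$, and its *charge* is $q_A=a(A)-b_A\in(\varepsilon-1,\varepsilon]$. The area is *unbalanced* if $q_A<-\varepsilon$. For a vector $v$ on $V$, let $v^\circ$ be $v$ with the entries of unbalanced areas set to 0.

A *seed* is a set of areas with a center and a radius. Along a path $A_0,A_1,\dots$ that starts in a seed of radius $t_0$, put $t_i=\max(t_{i-1}+\ell(A_{i-1},A_i),\tau_{A_i})$. The *arrival time* $\theta(A)$ is the least such value at $A$, or $\infty$ if there is no seed. We repeat the following round, choosing the seeds afresh each time.

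> 1. Each unbalanced $A$ forms a seed $\{A\}$ with center $A$ and radius $\max(1,\tau_A)$.
> 2. For $r=1,5,25,\dots$ up to $\Lambda$, consider each $A$ in turn. If currently $\theta(A)>3r$, and some bump $\psi$ at $(A,r)$ in $(V,D)$ has $|\langle\psi,q^\circ\rangle|>\varepsilon r$, make $B(A,r)$ a seed with center $A$ and radius $r$.
> 3. Put $\bar\theta=\min(\theta,\Lambda)$ and $R=\min_A\bar\theta(A)$. Draw $\xi$ with $\Pr[\xi\ge t]=(R/t)^2$ for $t\ge R$. If $\xi<\Lambda$, put $\rho=\xi$. Otherwise draw $\rho$ uniformly from $[\Lambda,2\Lambda]$; this round is then the last.
> 4. Let $\tau$ be the least power of 5 exceeding $\rho$. Among the areas with $\theta\le\rho$, join those with $\ell\le\tau$. Each connected component becomes a new area of toll $\tau$, and its members are its *children*.

The test in step 2 amounts to two linear programs. We record four facts.

**(F1)** We have $\theta(A)\ge\max(1,\tau_A)$ and $\theta(B)\le\max(\theta(A)+\ell(A,B),\tau_B)$. Hence $\theta(B)\le\theta(A)+D(A,B)$. For the first inequality, note that a ball chosen in step 2 contains at least two areas, so its tolls are at most $r$.

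**(F2)** Seeds are disjoint, and on each seed $\theta$ equals its radius. Indeed, $\theta>2r$ on a ball when it is chosen, and later radii are at least $r$. In particular, an unbalanced $A$ has $\theta(A)\le D(A,B)$ for all $B\ne A$.

**(F3)** Every bump at $(A,r)$ with $r\le\bar\theta(A)/15$ has $|\langle\psi,q^\circ\rangle|\le5\varepsilon r$. For $r<1$ the ball is a singleton. Otherwise, round $r$ up to a power of 5 and use the fact that step 2 did not choose that ball.

**(F4)** Children have tolls at most $\tau/5$. Each seed of radius at most $\rho$ lies in one new area. Each child is joined to the center of such a seed by a path of its siblings of total $\ell$-length at most $\rho$.

Tolls never exceed $10\Lambda$, and every round but the last raises the toll of some point. So there are polynomially many rounds, and all areas ever formed make up a laminar family.

For the analysis of a round, adjoin a point $\infty$ with $\theta(\infty)=\bar\theta(\infty)=D(\cdot,\infty)=\infty$. For $A\ne B$, let $\delta_t(A,B)$ be $\min(D(A,B),t)$, $t$ or $0$, according as both, one or neither of $A,B$ have $\bar\theta\le t$. Each $\delta_t$ is a pseudometric, so $D^*=\mathbb E\,\delta_\xi$ is a metric.

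Put $\omega_A=(R/\bar\theta(A))^2$. Integration and (F1) give $D^*(A,\infty)=2\omega_A\bar\theta(A)$ and
$$\omega_A\min(D(A,B),\bar\theta(A))\le D^*(A,B)\le3\max(\omega_A,\omega_B)\,D(A,B).\tag{1}$$

**Lemma 9** (Stretch). *Let $x,y\in P$ be at distance $l>0$. Let $L$ be the maximum of $l$ and of all tolls their areas have while these areas are distinct. Then $\mathbb EL=O(l)$. The sum over all rounds of the $D^*$-distance between their areas also has expectation $O(l)$.*

*Proof.* Let their areas be $A\neq B$, with $\theta(A)\le\theta(B)$. Suppose that the round raises the maximum. Then $\tau>\max(l,\tau_B)$, so $\rho\ge\max(l/5,\tau_B)$, because nonzero tolls are powers of 5. The areas are not merged, so $\theta(A)\le\rho<\theta(B)$. By (F1),
$$\rho\in[t,t+l),\qquad\text{where }t=\max(\theta(A),l/5,\tau_B).$$
The last round therefore adds at most $10\Lambda\cdot l/\Lambda=10l$ in expectation. For the other rounds,
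$$\mathbb E[5\xi;\ t\le\xi<t+l]\le10\,lR^2/t^2\le360\,l\Pr[\xi\ge t+l].$$
If $\xi\ge t+l$, then the areas merge or the round is the last. This happens at most once, so $\mathbb EL\le371\,l$.

In the round that merges the areas or ends the process, $\delta_\xi\le L$. In an earlier round, a positive $\delta_\xi$ is at most a new toll of $x$ or $y$. These tolls grow geometrically, so $\sum\delta_\xi\le3.5L$. ∎

### 3.3 Gathering the charge of an area

Each area $A$ receives a *root* $c_A\in A$ and a *skeleton*, which is a set of edges between its points. Let $d_A$ be the shortest-path pseudometric on $A$ in which the skeleton edges have length 0.

**Lemma 10** (Nesting). *Roots and skeletons can be computed so that $d_A(x,c_A)\le3\tau_A$ for all $x\in A$. If a new area $A$ contains $N$ seeds, the roots of their centers are at $d_A$-distance 0 from $c_A$. Its skeleton extends those of its children $B$ by length at most $7N\tau_A+14\sum_B\tau_B$.*

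*Proof.* Let $\tau=\tau_A$, and mark the centers of the seeds. From each child, follow a simple path as in (F4) to the first marked child. Let $s$ be the sum of the unmarked tolls on this path. With the skeletons contracted, it has length at most $\tau+6s+3\tau/5$.

While some child has $s>\tau/5$, add its path through the roots to the skeleton, and mark the children on it. This costs at most $14s$.

Afterwards every point is within $3\tau$ of a marked root, and the marked roots form at most $N$ classes at distance 0. The children are connected by pairs with $\ell\le\tau$. So at most $N-1$ paths, each of length at most $7\tau$, join all the classes. Let $c_A$ be any marked root. ∎

When $A$ is formed, we also move the charges of its children from their roots to $c_A$, by a cheapest flow in $d_A$. Let $G(A)$ be the length of its skeleton plus the cost of these flows for $A$ and all its descendants.

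Charges add up modulo 1. By induction, we obtain an integer vector $y_A$ on $A$ with $|y_A|=b_A$, and a flow $g_A$ of $d_A$-cost at most $G(A)$, such that
$$a-y_A-\operatorname{div}g_A=q_A\mathbf 1_{c_A}\quad\text{on }A.\tag{2}$$

Fix a solution $z^*\ge0$ of cost $T^*=T(z^*)$. Let $f^*$ be an optimal flow that sends each client directly to its facility. Let $w=z^*-a+\operatorname{div}f^*\geq 0$ be the unused capacity. We project these objects to any partition $V$. Then $m_A=z^*(A)-b_A$ satisfies $q-m+w=\operatorname{div}f^*$. The *flux* of a flow at an area is its inflow plus its outflow, and $\phi_A$ denotes the flux of $f^*$.

**Lemma 11.** *There are an absolute constant $C$ and random numbers $X_A\ge0$ such that $G(A)\le X_A+C\tau_Aw(A)$ for each final area $A$, and $\mathbb E\sum X_A=O(T^*)$.*

*Proof.* Condition on the state at the start of a round.

*The vector $q^\circ$ is quiet in $D^*$ for $\kappa=D^*(\cdot,\infty)$.* Let $\psi$ be a $D^*$-bump at $(A,\omega_Ar)$, with $r\le\bar\theta(A)/15$. By (1), it vanishes outside the $D$-ball $B(A,r)$. On $B(A,2r)$ we have $\bar\theta\ge\frac{13}{15}\bar\theta(A)$, so (1) gives $D^*\le4\omega_AD$ there. Since also $\psi\le\omega_Ar$, the function $\psi/(4\omega_A)$ is a $D$-bump at $(A,r)$. Now (F3) gives $|\langle\psi,q^\circ\rangle|\le\eta\,\omega_Ar$.

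By (F2) and (1), an unbalanced $A$ has $\kappa(A)\le2D^*(A,B)$ for all $B\ne A$. Hence $\|q^\circ-m^\circ+w^\circ\|=O(D^*(f^*))$. Lemma 8(b) gives a flow $g$ on $V\cup\{\infty\}$, independent of $\rho$, with
$$q^\circ=\operatorname{div}g+\sigma,\qquad -w\le\sigma\le w,\qquad D^*(g)=O(D^*(f^*)).$$

The density of $\rho$ at $t$ is at most $8R^2/t^3$. Moreover $t^{-2}\min(D,t)$ decreases in $t$. Writing $\theta=\theta(A)$ and $D=D(A,B)$, we get from (1)
$$\mathbb E[\rho;\ \theta\le\rho<\theta+D]+\mathbb E[D;\ \rho\ge\theta+D]\le12(R/\theta)^2\min(D,\theta)\le12D^*(A,B).\tag{3}$$

*Moving the charges.* Unbalanced children are centers of seeds, so their charges move for free. For $q^\circ$ we imitate $g$. Consider an arc with ends $A,B$, where $\theta(A)\le\theta(B)$.

If $\theta(A)+D(A,B)\le\rho$, a shortest $D$-path between them lies in one new area. There it joins the two roots at cost at most $7D(A,B)$. Otherwise, connect each end that has $\theta\le\rho$ to its new root, at cost at most $3\tau\le15\rho$.

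By (3), the expected cost over all arcs is $O(D^*(g))$. Moving $\sigma$ to the root of a new area $A'$ costs at most $3\tau w(A')$.

*Counting the seeds.* Each seed $Z$, of radius $t$, satisfies $\varepsilon\le w(Z)+x_Z$, with $x_Z$ defined as follows.

- For an unbalanced area $A$, put $x_Z=\phi_A$. The inequality holds because $q_A$ is farther than $\varepsilon$ from every integer.
- For a ball, put $x_Z=\sum g_e\min(D(e)/t,1)$, over the arcs $e$ with an end in $Z$. The inequality follows by testing $q^\circ=\operatorname{div}g+\sigma$ against the bump of step 2.

So a new area $A'$ with $N$ seeds has $\varepsilon N\tau\le\tau w(A')+5\rho\sum_{Z\text{ in }A'}x_Z$. We have $\mathbb E[\rho;\ \rho\ge t]\le8R^2/t$. By (F2) and the last inequality of (3), the terms in $x_Z$ have total expectation $O(D^*(g)+D^*(f^*))$.

*Summing.* Every area of positive toll contained a seed when it was formed. So the terms $14\sum\tau_B$ of Lemma 10 total at most 14 times the terms $N\tau$. Tolls grow geometrically, so the terms involving $w$ inside a final area $A$ total $O(\tau_Aw(A))$. Let $X_A$ collect the other terms. Their expected sum is $O(\mathbb E\sum_{\text{rounds}}D^*(f^*))$, which is $O(T^*)$ by Lemma 9. ∎

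### 3.4 Restricting the optimal solution

From now on $V,D,b,q$ refer to the final areas. A *restricted solution* consists of a set $\mathcal O\subseteq V$, a flow $f$ on $V$, and *overflows* $o\ge0$, such that
$$q_A-\operatorname{div}f(A)\le\begin{cases}1/100+o_A&\text{if }A\in \mathcal O,\\0&\text{otherwise.}\end{cases}$$
The next theorem collects what the decomposition achieves.

**Theorem 12.** *There are a restricted solution and numbers $e,Y\ge0$, determined by the run of the decomposition, with $\mathbb EY=O(T^*)$ and the following properties.*

1. *$G(A)\le X_A+C\tau_Aw(A)$ for all $A\in V$, and $\sum_A(X_A+\tau_A\phi_A)\le Y$.*
2. *$D(f)+\Lambda|o|\le Y$, and $|b|+|\mathcal O|+e\le|z^*|+Y/\Lambda$.*
3. *$\sum_A\tau_As_A\le Y+10\Lambda e$, where $s_A=(z^*(A)-b_A-\mathbf 1_{\mathcal O}(A))^+$.*

*Proof.* Property 1 follows from Lemmas 9 and 11. For the rest, condition on the state at the start of the last round, and denote its objects by $V_0,D_0,b_0,q_0,m_0,\theta$. By Lemma 9, $T_0=D_0(f^*)$ has expectation $O(T^*)$.

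The first two steps below do not depend on $\rho$. As in the proof of Lemma 9, the last round stretches each edge, and hence each $D_0$-distance, by a factor of at most 11 in expectation.

*Step 1: restoring the bases.* Join each $A\in V_0$ to $\infty$ by an edge of length $\bar\theta(A)$, and take shortest paths. By (F3), $q_0^\circ$ is quiet for $\kappa=\bar\theta$, both in this metric and in $D_0$. By (F2), $\|q_0^\circ-m_0^\circ+w^\circ\|=O(T_0)$.

Take the assignment of Lemma 8(a), and consider the negative units at areas with $\bar\theta\ge\Lambda/2$. If the route of such a unit avoids $\infty$, move a facility to it from its partner. Otherwise the route has length at least $\Lambda/2$, and we add a new facility.

This changes $m_0$ into a vector $m_1$ with $|m_1|\le|m_0|+O(T_0/\Lambda)$. It is nonnegative on balanced areas with $\theta\ge\Lambda/2$. Adding a unit flow for each move gives $f_1$ with $q_0-\operatorname{div}f_1\le m_1$ and $D_0(f_1)=O(T_0)$.

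*Step 2: unloading the extra facilities.* Let $S$ consist of the balanced areas with $\theta>\Lambda$ and $m_1\ge1$. Choose a flow $f$ and $o\ge0$ that minimize $D_0(f)+\Lambda|o|$, subject to $q_0-\operatorname{div}f$ being at most $1/100+o$ on $S$ and at most $m_1$ elsewhere. By duality, the minimum equals
$$\langle\psi,\,q_0-m_1\mathbf 1_{V_0\setminus S}\rangle-\tfrac1{100}\textstyle\sum_{s\in S}\psi(s)$$
for some 1-Lipschitz $\psi\ge0$ with $\psi\le\Lambda$ on $S$.

Take $\psi'$ from Lemma 7. Areas within $\Lambda/30$ of $S$ have $\theta>\Lambda/2$. By (F2) they are balanced, so $m_1\ge0$ there. Thus $\psi-\psi'$ contributes at most $3\eta\sum_S\psi(s)$, which the last term absorbs. The minimum is therefore at most $\langle\psi',q_0-m_1\rangle\le31D_0(f_1)=O(T_0)$.

Put $z_2=b_0+m_1+\lfloor2o\rfloor$, with $o=0$ outside $S$. The flow $f$ is feasible for $z_2$, and $|z_2|\le|z^*|+O(T_0/\Lambda)$.

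*Step 3: passing to the final areas.* Project $f$ to $V$, and put
$$n_A=z_2(A)-b_A,\qquad \mathcal O=\{A:n_A\ge1\},\qquad e=\textstyle\sum_A(n_A-1)^+.$$
Then $q-\operatorname{div}f\le n$, which gives the required bound outside $\mathcal O$.

Call $A\in V$ *remote* if it is unbalanced or was formed in the last round. A remote area is at distance at least $\Lambda$ from all others; for an unbalanced area that was not touched, this follows from (F2) and $\theta>\rho$. So the fluxes of $f$ at remote areas total at most $2D(f)/\Lambda$.

An area that is not remote has $n_A\ge0$, and it lies in $\mathcal O$ exactly when it lies in $S$. It keeps its overflow. For a remote area in $\mathcal O$, let $o_A$ be its flux, which suffices because $q_A\le\varepsilon$.

If $n_A\le-1$, then $A$ is remote and $\operatorname{div}f(A)\ge q_A-n_A\ge\varepsilon\,n_A^-$. Therefore
$$|b|+|\mathcal O|+e=|z_2|+\textstyle\sum_An_A^-\le|z^*|+O(T_0+D(f))/\Lambda.$$

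Finally, $s_A$ is at most $(n_A-1)^+$ plus the number of facilities moved out of $A$ in Step 1. Each such move has $D$-length at least $\tau_A$, and $\tau_A\le10\Lambda$.

Let $Y$ be a large enough constant times the sum of $T_0$, $D(f)$, the $D$-length of the moves, and $\sum(X_A+\tau_A\phi_A)$. All three properties follow. ∎

## 4 Solution phase

### 4.1 Solving the restricted problem

Suppose that each area has a penalty $\pi_A\ge0$, paid unless it receives an extra facility. For $S\subseteq V$, let
$$h(S)=\pi(V\setminus S)+\min\{D(f):q-\operatorname{div}f\le0\text{ outside }S\}.$$

**Lemma 13.** *For each $i$, one can compute a set $S$ of size $i$ such that $h(S)\le6h(\mathcal O)$ for all sets $\mathcal O$ of size $i$.*

*Proof.* Let $i\ge1$. Perform single swaps as long as one lowers $h$ by more than $h(S)/(6i)$. This takes polynomial time.

Split positive charges into *tokens* and negative charges into *slots*, each of mass $1/U$. The flow problem assigns each token to a slot of its own or to a member of the set.

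Superpose optimal assignments for $S$ and $\mathcal O$, giving each edge a private copy of its endpoint in $S$ or $\mathcal O$. Each component is an alternating cycle, or an alternating path with an $S$-edge at one end and an $\mathcal O$-edge at the other. Let $c$ and $c^*$ be its costs in the two assignments. Components can be switched independently. In particular, $c\le c^*$ unless the component ends at a member of $\mathcal O$.

Let $\nu(u)$ be a member of $S$ nearest to $u\in \mathcal O$. If $u$ is the only preimage of $\nu(u)$, pair $u$ with $\nu(u)$. Pair the other members of $\mathcal O$ with members of $S$ that have no preimage, using each at most twice. This is possible because $|S|=|\mathcal O|$.

For a pair $(s,u)$, we bound $h(S-s+u)$. Switch the components whose $\mathcal O$-end is $u$, and those whose $S$-end is $s$. If one of the latter ends at $u'\in \mathcal O\setminus\{u\}$, send its last token on to $\nu(u')\ne s$. Since $D(u',\nu(u'))\le D(u',s)$, that component's cost rises by at most $2c^*$.

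Note that $s\in \mathcal O$ implies $s=u$, and that merely deleting $s$ cannot lower $h$. Summing over the pairs gives
$$-h(S)/6\le\textstyle\sum(c^*-c)+4\sum c^*+2\pi(S\setminus \mathcal O)-\pi(\mathcal O\setminus S)\le5h(\mathcal O)-h(S).\qquad∎$$

**Lemma 14.** *Let $\mu>0$, and suppose that all $\pi_A\le\mu/100$. One can compute a set $S$, an integer vector $n\ge\mathbf 1_S$, and a flow $g$ with $q-\operatorname{div}g\le n$, such that for every restricted solution $(\mathcal O,f,o)$,*
$$D(g)+\pi(V\setminus S)+\mu|n|\le\mu|\mathcal O|+62E,\qquad E=D(f)+\pi(V\setminus \mathcal O)+\mu|o|.$$

*Proof.* For each set $S$ from Lemma 13, minimize $D(g)+2\mu\sum_{s\in S}(L_s-\frac12)^+$, where the load $L=q-\operatorname{div}g$ must be nonpositive outside $S$. Take $n_s=\max(1,\lceil L_s\rceil)\le1+2(L_s-\frac12)^+$ on $S$, and $n=0$ elsewhere. Return the best candidate.

Let $\mathcal O'$ be a maximal subset of $\mathcal O$ with pairwise distances above $4\mu$, and let $t=|\mathcal O\setminus \mathcal O'|$. Send the positive loads of the removed areas to $\mathcal O'$, counting them as overflow. This gives a restricted solution $(\mathcal O',f',o')$ with
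$$D(f')+\pi(V\setminus \mathcal O')\le4E+\mu t/20,\qquad\mu|o'|\le E+\mu t/100.$$

Consider the candidate with $|S|=|\mathcal O'|$. By duality, its minimum equals $\langle\psi,q\rangle-\frac12\sum_S\psi(s)$ for some 1-Lipschitz $\psi\ge0$ with $\psi\le2\mu$ on $S$. Put $\psi'=\min(\psi,2D(\cdot,S))$. Then $\langle\psi',q\rangle+\pi(V\setminus S)\le2h(S)$.

The difference $\psi-\psi'$ is nonnegative and 3-Lipschitz. At $u\in \mathcal O'$ it is at most $(\psi(s)-D(u,s))^+$, where $s\in S$ is nearest to $u$. For each $s$, this bound is positive for at most one $u\in \mathcal O'$. Hence
$$\langle\psi-\psi',q\rangle\le3D(f')+2\mu|o'|+\tfrac1{100}\textstyle\sum_S\psi(s).$$
The value of the candidate is therefore at most
$$\mu(|\mathcal O|-t)+15(4E+\mu t/20)+2(E+\mu t/100)\le\mu|\mathcal O|+62E.\qquad∎$$

### 4.2 Solving the linear problem

Call a final area *small* if $G(A)\le4C\tau_A$. Its diameter is then at most $(4C+6)\tau_A$.

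For a small area, we may also have computed *separate solutions*, which serve the clients of $A$ by facilities in $A$. For $i\in\{0,1\}$, let $F_A(i)$ be the minimum of $G(A)$ and the costs of the computed separate solutions with at most $b_A+i$ facilities.

**Lemma 15.** *Given $S,n,g$ as in Lemma 14, one can compute an integer vector $z\ge0$ with $|z|=|b|+|n|$ and $T(z)\le C_1\big(D(g)+\sum_AF_A(\mathbf 1_S(A))\big)$, for an absolute constant $C_1$.*

*Proof.* In each area use the option that attains the minimum, namely (2) or a separate solution. Add facilities at the root until there are $b_A+n_A$. Contract the skeletons of the areas that use (2).

Route $g$ between the roots along shortest $D$-paths. Since each edge is at least as long as the tolls at its ends, this costs $O(D(g))$. An area with a separate solution forwards its net inflow to its unused capacity. Being small, it does so at cost $O(\tau_A)$ per unit.

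Now restore the skeleton edges. If one carries flow $t$, delete $\lfloor t\rfloor$ units of that flow and transfer $\lfloor t\rfloor$ facilities from its head to its tail. Feasibility is preserved, and the edge now costs at most its length.

This may create negative entries of $z$. An optimal flow for $z$ contains a fractional matching of all negative units into the positive ones. So there is an integral matching of cost at most $T(z)$. Cancelling along it makes $z\ge0$ and at most doubles $T(z)$. ∎

*Proof of Theorem 2.* Build the areas. Apply Lemma 14 with $\mu=\lambda/C_1$ and $\pi_A=F_A(0)-F_A(1)\le40C\Lambda$, and then apply Lemma 15. We take $\Lambda$ to be a small constant multiple of $\lambda$, so that $\pi_A\le\mu/100$. By Theorem 12,
$$T(z)+\lambda|z|\le62C_1\textstyle\sum_AF_A(\mathbf 1_{\mathcal O}(A))+O(\lambda/\Lambda)\,Y+\lambda|z^*|-\lambda e.\tag{4}$$

*A first algorithm.* Use no separate solutions. The sum in (4) is then at most $Y+10C\Lambda|w|$. For a small enough constant ratio $\Lambda/\lambda$, there is thus a constant $\beta_1$ with
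$$\mathbb E[T(z)+\lambda|z|]\le\beta_1T^*+\lambda|z^*|+\tfrac\lambda8\,(|z^*|-a(P)).\tag{5}$$

*Nearly full instances.* Suppose that at most $j$ facilities are allowed, where $W=j-a(P)\in[0,2]$. If $\sum\lceil a_x\rceil\le j$, the optimum is 0. Otherwise the optimum $T^*$ lies between $1/U$ and $a(P)\operatorname{diam}P$, so we can try all relevant powers of 2 for $\lambda$.

Take $4\beta_1T^*\le\lambda\le8\beta_1T^*$. By (5), the nonnegative variable $T(z)+\lambda(|z|-a(P))$ has mean at most $\lambda(W+\frac12)$. With probability at least $1/6$ it is below $\lambda(W+1)$, and then $|z|\le j$ and $T(z)<3\lambda$.

Repeat polynomially often and keep the best feasible result, falling back on $j$ facilities at one point. We obtain a feasible solution of expected cost $O(T^*)$.

*The final algorithm.* For each small $A$ and each $i\in\{0,1\}$ with $i>q_A$, use this routine to compute a separate solution with at most $b_A+i$ facilities. For $i=\mathbf 1_{\mathcal O}(A)$ we claim that, conditionally on the decomposition,
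$$\mathbb EF_A(i)=O\big(X_A+T_A^*+\tau_A(s_A+\phi_A)\big),\tag{6}$$
where $T^*_A$ is the cost of the arcs of $f^*$ inside $A$.

We have $w(A)\le s_A+\phi_A+(i-q_A)$, and $i-q_A<2$. If $i\le q_A$, then (6) follows from $G(A)\le X_A+C\tau_Aw(A)$. If $A$ is not small, it follows in the same way, because $2C\tau_A<G(A)/2$.

In the remaining case, restrict $z^*$ to $A$, and delete or add facilities until there are $b_A+i$. At most $s_A+\phi_A$ units of mass lose their facility, and there is enough capacity for them within distance $O(\tau_A)$. This bounds the optimum of the separate instance and proves (6).

By (6) and Theorem 12, the sum in (4) has expectation $O(T^*+\Lambda\,\mathbb Ee)$. The constant depends on $\beta_1$, but not on the ratio $\Lambda/\lambda$ used in the final algorithm. Choose this ratio so small that $-\lambda e$ absorbs the term in $e$. ∎

### 4.3 Opening at most $k$ sites

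We return to the original metric and to costs $d^p$. The next lemma is Li's argument [21], applied to these costs.

**Lemma 16.** *Suppose we have a clustering with $t$ clusters and cost $K$, and a capacity-respecting assignment to a set of sites with cost $K'$. Then one can compute a capacity-respecting assignment to at most $t$ of these sites with cost $O(K+K')$.*

*Proof.* Move the clients to their cluster centers. The transportation problem from the centers to the sites has value $O(K+K')$. A basic optimal solution is a forest in which each tree has at most one site that is not full. A tree with $t'$ centers carries mass at most $t'$, so it uses at most $t'$ sites. ∎

*Proof of Theorem 1.* Solutions of cost 0 are easy to find, so assume $\mathrm{OPT}>0$. By Lemma 16, applied with a cheapest assignment to all sites, it suffices to find a clustering with at most $k$ clusters and cost $O(\mathrm{OPT})$.

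Try polynomially many powers of 2 for $\lambda$, including all those between $\mathrm{OPT}/(2k)$ and $4\beta\,\mathrm{OPT}$. In this range, Corollary 6 and Markov's inequality give
$$K+\lambda(k'-k)\le2\beta\,\mathrm{OPT}\tag{7}$$
with probability at least $1/(4k+2)$. For each $\lambda$, keep the run minimizing $K+\lambda k'$ among polynomially many. Then (7) holds throughout the range with probability at least $2/3$.

The largest price in the range gives $k'\le k$. If the smallest does too, then its cost is at most $(2\beta+1)\mathrm{OPT}$ and we are done.

Otherwise some price $2\lambda$ gives $k_1\le k$ clusters at cost $K_1$, while $\lambda$ gives $k_2>k$ clusters at cost $K_2$. Put $\zeta=(k_2-k)/(k_2-k_1)$. By (7), $K_2\le2\beta\,\mathrm{OPT}$ and
$$\zeta K_1\le2\beta\,\mathrm{OPT}+2\lambda(k_2-k)\le6\beta\,\mathrm{OPT}.$$

Regard the $k_2$ centers as sites. Lemma 16 gives a new assignment, of cost $O(K_1+K_2)$, that leaves at least $k_2-k_1$ of them unused. Draw an arc for each client from its old site to its new one. Decompose these arcs into cycles and paths, where each path leads from a site that loses load to one that gains load.

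Reassigning the clients on the paths that start at an unused site empties that site. Doing so for any set of unused sites respects the capacities. Choose the $k_2-k$ unused sites whose paths are cheapest in the new assignment. At most $k$ clusters remain, and they cost at most $K_2+O(\zeta(K_1+K_2))=O(\mathrm{OPT})$.

The algorithm tries every price and every consecutive pair of prices, and returns the best feasible result. ∎

## References

1. M. Adamczyk, J. Byrka, J. Marcinkowski, S. M. Meesum, M. Włodarczyk. Constant-factor FPT approximation for capacitated $k$-median. ESA 2019.
2. S. Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. *J. ACM*, 1998.
3. V. Arya, N. Garg, R. Khandekar, A. Meyerson, K. Munagala, V. Pandit. Local search heuristics for $k$-median and facility location problems. *SIAM J. Comput.*, 2004.
4. Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.
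5. P. S. Bradley, K. P. Bennett, A. Demiriz. Constrained $k$-means clustering. Microsoft Research technical report, 2000.
6. H. Brezis, L. Nirenberg. Degree theory and BMO, part I. *Selecta Math.*, 1995.
7. J. Byrka, B. Rybicki, S. Uniyal. An approximation algorithm for uniform capacitated $k$-median problem with $1+\epsilon$ capacity violation. IPCO 2016.
8. G. Calinescu, H. Karloff, Y. Rabani. Approximation algorithms for the 0-extension problem. SODA 2001.
9. M. Charikar, S. Guha, É. Tardos, D. B. Shmoys. A constant-factor approximation algorithm for the $k$-median problem. STOC 1999.
10. K. Cheng, G. Mo, H. Ding. Constant-factor approximation for capacitated clustering in low dimension with $(1+\epsilon)k$ centers. arXiv:2610.40625, 2026.
11. V. Cohen-Addad. Approximation schemes for capacitated clustering in doubling metrics. SODA 2020.
12. V. Cohen-Addad, J. Li. On the fixed-parameter tractability of capacitated clustering. ICALP 2019.
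13. H. Dai, S. Li. Simpler algorithms for capacitated $k$-median with $(1+\epsilon)$-violations using new inequalities. arXiv:2610.23348, 2026.
14. G. Demirci, S. Li. Constant approximation for capacitated $k$-median with $(1+\epsilon)$-capacity violation. ICALP 2016.
15. M. X. Goemans, D. P. Williamson. A general approximation technique for constrained forest problems. *SIAM J. Comput.*, 1995.
16. A. Gupta, K. Tangwongsan. Simpler analyses of local search algorithms for facility location. arXiv:0809.2554, 2008.
17. M. Henzinger, D. Leniowski, C. Mathieu. Dynamic clustering to minimize the sum of radii. arXiv:1707.02577, 2017.
18. K. Jain, V. V. Vazirani. Approximation algorithms for metric facility location and $k$-median problems using the primal-dual schema and Lagrangian relaxation. *J. ACM*, 2001.
19. S. Khuller, Y. J. Sussmann. The capacitated $k$-center problem. *SIAM J. Discrete Math.*, 2000.
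20. M. R. Korupolu, C. G. Plaxton, R. Rajaraman. Analysis of a local search heuristic for facility location problems. *J. Algorithms*, 2000.
21. S. Li. On uniform capacitated $k$-median beyond the natural LP relaxation. SODA 2015.
22. R. R. Mettu, C. G. Plaxton. The online median problem. *SIAM J. Comput.*, 2003.
23. M. Sekanina. On an ordering of the set of vertices of a connected graph. *Publ. Fac. Sci. Univ. Brno*, 1960.
24. A. Vakilian. Tight approximations for pairwise fair clustering via scalar repair on tree embeddings. arXiv:2611.40409, 2026.
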